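\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,url,cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\str}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathrm{poly}}

\title{Explicit Linear Sketches from Randomized Turnstile Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomized turnstile streaming algorithms are known to be equivalent to linear sketches, but only in an existential sense: the sketching matrix and the decoder are advice strings, which can be exponentially longer than the memory of the algorithm. We make the equivalence constructive. Given any randomized algorithm that uses $S$ bits on streams of polynomial length in dimension $n$, a single black-box compiler produces a linear sketch of $O(S)$ bits which is sampled, updated and decoded in $O(S\log n)$ space, with no advice. This combines the explicitness that Kallaugher and Price~\cite{KP20} obtained for deterministic algorithms with the sketch size and polynomial stream length of the non-explicit theorem of Jiang, Liu and Yu~\cite{JLY26}. A variant has $2S$ rows with entries in $\{-1,0,1\}$, and is decoded in polynomial time whenever the algorithm runs in polynomial time. We also show that every black-box compiler needs time $2^{\Omega(S)}$ to produce the matrix.
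\end{abstract}

\section{Introduction}

A turnstile streaming algorithm sees a vector $x\in\Z^n$ as a sequence of updates $x_j\leftarrow x_j\pm1$, and must answer a question about $x$ using little memory. Nearly all such algorithms are linear sketches: they maintain $Ax$ for a random matrix $A$. Linearity has benefits beyond saving space. Sketches of different streams can be added, the memory contents do not depend on the order of the updates, and correctness does not depend on the length of the stream.

A line of work~\cite{G08,LNW14,AHLW16,HLY19,JLY26} explains the prevalence of sketches by proving that a small streaming algorithm implies a small linear sketch. These theorems are a standard source of lower bounds. They do not give small-space algorithms, because they provide no way to compute the matrix or the decoder in small space. For an $S$-bit algorithm, the matrix takes about $nS$ bits to write down and the decoder is a table with about $2^S$ entries. Kallaugher and Price~\cite{KP20} drew attention to this gap and closed it for deterministic algorithms. However, most turnstile problems of interest require randomness.

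In this paper we close the gap for randomized algorithms. Informally, every turnstile algorithm that is correct on streams of polynomial length can be run as a linear sketch, at the cost of one logarithmic factor in the total space.

\paragraph{Explicit sketching for integer data.}
A \emph{problem} assigns a set of valid answers to every $x\in\Z^n$. This covers functions, approximations, promise problems and search problems. Throughout, $\cA$ is a turnstile algorithm whose entire configuration fits in $S$ bits and which tosses at most $r\ge1$ coins per update. When $\cA$ is required to be correct on streams of length $T$, we write $\Lambda=\lceil\log(rT)\rceil$ and assume, padding the memory if needed, that $S\ge\Lambda$. We also fix $0<\eps<1$ and an integer bound $D\ge 1$ on the norm $\|x\|_1$ of the final vector. In the usual regime all parameters are at most $\poly(n)$, so that $\Lambda=O(\log n)$.

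\begin{definition}[Explicit linear sketch]
An \emph{explicit linear sketch} consists of three procedures.
\begin{enumerate}
\item \textsc{Setup} samples a key, which determines a matrix $A\in\Z^{k\times n}$ and moduli $q_1,\ldots,q_k$.
\item \textsc{Column} receives the key and $j\in[n]$, and deterministically outputs the moduli and the $j$-th column of $A$.
\item \textsc{Decode} receives the key and the image of $Ax$ in $\Z_{q_1}\times\cdots\times\Z_{q_k}$, and outputs an answer.
\end{enumerate}
The \emph{size} of the sketch is $\sum_i\log q_i$. Its \emph{total space} also counts the key and the work space of all three procedures. It has \emph{error} $\delta$ if for every $x$ with $\|x\|_1\le D$ the answer is valid with probability at least $1-\delta$.
\end{definition}

In our theorems the three procedures are fixed programs. They receive the numerical parameters, and may run the routines of $\cA$ on memory states of their choice. They know nothing about the problem being solved. Below, $C_0$ is a large absolute constant.

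\begin{theorem}\label{thm:ternary}
Suppose that $\cA$ solves a problem with error $\delta$ on all streams of length at most $T=\lceil C_0n^2SD^2/\eps^2\rceil$. Then the problem has an explicit linear sketch with error $\delta+\eps$ and total space $O(S\Lambda)$, whose matrix has at most $2S$ rows and entries in $\{-1,0,1\}$. The decoder makes at most $T$ calls to the update routine of $\cA$ and one call to its output routine, and takes $\poly(T,r)$ additional time.
\end{theorem}

In particular, a polynomial-time streaming algorithm yields a sketch with a polynomial-time decoder. To our knowledge this was not known even with the matrix given as advice. \Cref{thm:ternary} follows from \Cref{thm:simulation}, which preserves the whole output distribution and so applies to sampling problems too. For nonnegative $x$, it suffices that $\cA$ be correct on strict turnstile streams. The theorem also holds for updates modulo $p$, where it gives a $\Z_p$-linear sketch with $2S$ rows (Remark~\ref{rem:modular}).

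\paragraph{Extension to sketches of optimal size.}
The sketch above has size $O(S\log (2D))$. If we give up fast decoding, then it can be compressed to within a constant factor of the memory of $\cA$.

\begin{theorem}\label{thm:optimal}
Suppose that $\cA$ solves a problem with error $\delta$ on all streams of length at most $T=\lceil(2C_0nSD/\eps)^{75}\rceil$. Then the problem has an explicit linear sketch with error $\delta+\eps$, size $O(S)$ and total space $O(S\Lambda)$.
\end{theorem}

We prove this in \Cref{sec:optimal}, making no effort to optimize the exponent. We do not know whether the factor $\Lambda$ in the total space can be removed.

\paragraph{Running time.}
In both theorems, \textsc{Setup} and \textsc{Column} take time $2^{O(S\Lambda)}$. An exponential dependence on $S$ cannot be avoided. We show in \Cref{sec:lower} that a black-box compiler needs $\Omega(2^{S/2})$ calls to $\cA$ to produce any sketch that saves even three bits.

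\paragraph{Techniques.}
As in~\cite{HLY19,JLY26}, we feed $\cA$ a sequence of random vectors with sum $V$, followed by the correction $x-V$. Those works condition on the entire sequence of memory states and use the large Fourier coefficients of the resulting distributions as the rows of the matrix. Neither the sequence of states nor even one such row fits in small space.

We keep a single state $\sigma$, reached after a random number of steps. Suppose that two choices $X,X'$ for the next random vector lead from $\sigma$ to the same state. An entropy argument shows that, typically, the law of $V$ given $\sigma$ is almost invariant under translation by $X-X'$. So $\cA$ cannot tell $x$ from $x+X-X'$. A second entropy argument gives a set $I$ of at most $2S$ coordinates such that every other coordinate $j$ has many collisions with $X-X'=\pm(e_j-a_j)$, where $a_j\in\{-1,0,1\}^I$. The vectors $a_j$ are the columns of $A$. Then $\cA$ cannot tell $x$ from the sparse vector $Ax$, and the decoder just feeds it $Ax-V$.

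It remains to store the random vectors succinctly. Nisan's generator~\cite{N92} does not apply directly, since the stream uses its randomness twice and in two different orders: once vector by vector, and once coordinate by coordinate to cancel $V$. We therefore open the stream with one much larger random vector. The joint effect of this vector and the final correction is a combination of characters of the remaining sum, with coefficients of small total weight, and each character can be tracked in one pass. The search for collisions reads its randomness exponentially many times. We do not fool it; instead we apply the entropy arguments to the pseudorandom vectors themselves.

For \Cref{thm:optimal} we work in the lattice $\Z^I$, whose short vectors can be enumerated. We show that, up to translations invisible to $\cA$, a bounded multiple of this lattice is generated by only $O(S/\log T)$ pseudorandom vectors. What is left is a group of small exponent, which can be handled exactly.

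\paragraph{Distributed computing in the simultaneous communication model.}
Suppose that a stream is split among any number of players who share the key of \Cref{thm:optimal}. Each player processes its part in space $O(S\Lambda)$ and sends $O(S)$ bits. The messages can be added in any order, and a coordinator decodes their sum in space $O(S\Lambda)$. The local streams may be arbitrarily long and have arbitrarily large entries, since only the norm of the final sum matters. Earlier reductions for randomized algorithms bounded the communication of such a protocol, but not the memory of its participants.

\paragraph{Previous work.}
Building on Ganguly~\cite{G08}, Li, Nguyen and Woodruff~\cite{LNW14} and Ai, Hu, Li and Woodruff~\cite{AHLW16} proved the equivalence for algorithms that tolerate streams of at least doubly exponential length. Following Kannan, Mossel, Sanyal and Yaroslavtsev~\cite{KMSY18}, Hosseini, Lovett and Yaroslavtsev~\cite{HLY19} showed that length $O(n^2\log p)$ suffices for updates modulo $p$. Their paper is our starting point, although in their setting we need longer streams than they do. Jiang, Liu and Yu~\cite{JLY26} recently handled integer updates and polynomial length. They obtain $O(S)$ bits by showing that the relevant frequencies lie close to a finite group of order $2^{O(S)}$. All of these reductions are non-explicit, as discussed in~\cite{KP20,JLY26}. Our contribution is on the algorithmic side; the space lower bounds that follow from \Cref{thm:optimal} already follow from~\cite{JLY26}.

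The only explicit reduction we know of is that of Kallaugher and Price~\cite{KP20}. It turns a deterministic $S$-bit algorithm into an $S$-bit sketch with $O(S\log n)$ work space. Unless the problem is a total function, it needs streams of length exponential in $S$. They also show that the equivalence fails for streams of linear length and for streams with tightly bounded intermediate values, so some hypothesis like ours is necessary.

Several of our tools are borrowed. Extracting linear relations from colliding states goes back to~\cite{G08,LNW14,KP20}. Deducing almost invariance from slow entropy growth is standard for random walks on groups~\cite{KV83}. Indyk~\cite{I06} introduced Nisan's generator to sketching. \Cref{sec:optimal} uses the large sieve and Bogolyubov's positivity argument (for the latter, see~\cite{TV06}), and \Cref{sec:lower} adapts Shoup's generic group argument~\cite{S97}.

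\section{Sketching with ternary matrices}\label{sec:ternary}

\subsection{Model}
Logarithms and entropies are in base two, $\Delta$ denotes total variation distance, $e_j$ is the $j$-th unit vector, and $\ee(\theta)=\exp(2\pi i\theta)$. For $I\subseteq[n]$ we identify $\Z^I$ with the set of vectors in $\Z^n$ supported on $I$.

\paragraph{Streaming algorithms.}
The algorithm $\cA$ has an initialization routine, an update routine and an output routine. Each call to one of the first two reads at most $r$ fresh random bits, once and in order. The output routine may also be randomized. The routines halt and respect the space bound on every stream, whether or not they are correct on it. A \emph{state} is an element of $\{0,1\}^S$. For $v\in\Z^n$, let $\str v$ be the stream which, for $j=1,\ldots,n$ in turn, adds $v_j$ to coordinate $j$ using $|v_j|$ updates.

\paragraph{Masked streams.}
Let $N,B\ge2$ be powers of two. Let $R$ be the least power of two with $R\ge nNB$, and let $M=R+NB$. Then
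\begin{equation}\label{eq:ratio}
(M/R)^n\le(1+1/n)^n<3.
\end{equation}
We assume that $T\ge2nM+2SD$ and, as before, that $S\ge\Lambda$. In particular $N,B,M,T\le2^S$.

Choose uniformly and independently $t\in\{0,\ldots,N-1\}$, $X_0\in\{0,\ldots,R-1\}^n$, and \emph{blocks} $X_1,\ldots,X_N\in\{0,\ldots,B-1\}^n$. Put $V_i=X_0+\cdots+X_i$. The \emph{masked stream} for $x$ is
$$
\underbrace{\str{X_0}}_{\text{opening}}\ \underbrace{\str{X_1}\cdots\str{X_t}}_{\text{middle}}\ \underbrace{\str{x-V_t}}_{\text{closing}}.
$$
It ends at $x$ and has length at most $2nM+\|x\|_1$. If $x\ge0$, then no coordinate is ever negative. We write $\sigma_i$ for the state of $\cA$ after $\str{X_i}$, and $\tau$ for its final state. Finally, set
$$
\eta=\sqrt{(S+2)/N},\qquad \lambda=2^{-5S}.
$$

\paragraph{Simulation theorem.}
Our decoder reconstructs the final state of $\cA$.

\begin{theorem}\label{thm:simulation}
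There is an explicit linear sketch with total space $O(S\Lambda)$, at most $2S$ rows and entries in $\{-1,0,1\}$, with the following property. For every $x$ with $\|x\|_1\le D$, the decoder outputs a state whose law is within distance $20D\eta+2\lambda$ of the law of the state of $\cA$ after the masked stream for $x$. The decoder makes at most $T$ calls to the update routine and takes $\poly(T,r)$ additional time.
\end{theorem}

To deduce \Cref{thm:ternary}, take $B=2$, let $N$ be the least power of two with $N\ge1600(S+2)D^2/\eps^2$, and apply the output routine to the decoded state. Then $20D\eta\le\eps/2$ and $2\lambda\le2/T\le\eps/2$, while $2nM+2SD=O(n^2SD^2/\eps^2)$.

\begin{remark}\label{rem:modular}
For updates modulo $p$, represent inputs by $x\in\{0,\ldots,p-1\}^n$, take $D=np$, and let $\str v$ increment coordinate $j$ exactly $(v_j\bmod p)$ times. Apart from bounds on lengths, which remain valid, the proof uses only that the $j$-th part of $\str v$ is determined by $v_j$. So it applies unchanged. The decoder uses $Ax$ only through the stream $\str{Ax-V_t}$, and hence needs only $Ax\bmod p$.
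\end{remark}

\subsection{Proof of \Cref{thm:simulation}}

\paragraph{Three ways to run the algorithm.}
Each phase of the masked stream, together with the coins that $\cA$ tosses during it, is driven by a string of at most $2rT$ bits. For a block, the string lists for each $j$ the $\log B$ bits of the $j$-th entry, followed by $Br$ coins for the corresponding updates. The middle phase concatenates such strings. The opening is laid out in the same way, with $R$ in place of $B$, after $r$ coins for initialization. The string for the closing contains only coins.

Let $G:\{0,1\}^\ell\to\{0,1\}^{2rT}$ be Nisan's generator for read-once programs of width $2^{10S}$, with error $2^{-10S}$ (see \Cref{app:prg}). Thus $\ell=O(S\Lambda)$. When fewer bits are needed we use a prefix of its output. We consider three kinds of run.
\begin{itemize}
\item In the \emph{true run}, all strings are uniform.
\item In the \emph{seeded run}, the three phases are driven by $G(g_1),G(g_2),G(g_3)$, for independent uniform seeds $g_1,g_2,g_3$.
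\item In a \emph{perturbed run}, the opening and closing use uniform strings. Each block is driven by $G(g)\oplus\omega$, where $g$ is a fresh uniform seed, and $\omega$ is drawn independently from a distribution that depends only on the state at the start of the block.
\end{itemize}
The true run is the one on which $\cA$ is correct, and the seeded run is the one we implement. Perturbed runs are used only in the analysis.

We also allow the final vector to depend on $\sigma_t$. A \emph{target} is a function $y$ from states to $\Z^n$ with $\|y(\sigma)\|_1\le T-2nM$ for all $\sigma$. A run with target $y$ closes with $\str{y(\sigma_t)-V_t}$.

\begin{lemma}\label{lem:transfer}
Fix $t$ and a target $y$. The laws of $(\sigma_t,\tau)$ in the true run, the seeded run and any perturbed run are pairwise within distance $\lambda$.
\end{lemma}

\begin{proof}
We first change only the middle phase. Let $W=X_1+\cdots+X_t$. Fix a starting state $\alpha$ for this phase and $\xi\in\Z_M^n$. The pair $(\sigma_t,\ \xi\cdot W\bmod M)$ is computed from the driving string by a read-once program which stores the configuration of $\cA$, the current entry and a sum modulo $M$. Its width is at most $2^{3S}$. So using $G(g_2)$ changes the law of this pair by at most $2^{-10S}$. For any fixed $\omega$, the string $G(g)\oplus\omega$ fools the same programs as $G(g)$. Therefore, replacing the blocks one at a time, a perturbed middle phase changes the law by at most $N2^{-10S}\le2^{-9S}$. In both cases, for every state $\beta$, the quantity
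\begin{equation}\label{eq:character}
\E\left[1_{\sigma_t=\beta}\cdot\ee(\xi\cdot W/M)\mid\sigma_0=\alpha\right]
\end{equation}
changes by at most $2\cdot2^{-9S}$.

Now fix states $\alpha,\beta,\gamma$, and identify $\Z_M^n$ with $\{0,\ldots,M-1\}^n$. For $u\in\{0,\ldots,R-1\}^n$ let $f_1(u)=\Pr[\sigma_0=\alpha\mid X_0=u]$, and let $f_1$ vanish elsewhere. Let $f_2(u)$ be the probability that $\str{y(\beta)-u}$ takes $\cA$ from $\beta$ to $\gamma$. The sum $X_0+W$ never wraps around modulo $M$, and the middle phase is independent of $X_0$ given $\sigma_0$. Hence
$$
\Pr[\sigma_0=\alpha,\sigma_t=\beta,\tau=\gamma]=\E\left[1_{\sigma_t=\beta}\cdot h(W)\mid\sigma_0=\alpha\right],
$$
where
$$
h(w)=(M/R)^n\,\E_{u\in\Z_M^n}\left[f_1(u)f_2(u+w)\right]=(M/R)^n\sum_{\xi\in\Z_M^n}\overline{\widehat{f_1}(\xi)}\,\widehat{f_2}(\xi)\,\ee(\xi\cdot w/M).
$$
Both $f_1$ and $f_2$ take values in $[0,1]$. By Cauchy--Schwarz, Parseval and \eqref{eq:ratio}, the absolute values of the coefficients of $h$ sum to at most $3$. By the bound on \eqref{eq:character}, each of the $2^{3S}$ probabilities changes by at most $6\cdot2^{-9S}$. So either change of the middle phase moves the law of $(\sigma_t,\tau)$ by at most $3\cdot2^{-6S}$.

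To reach the seeded run we next change the opening. Fix $g_2$ and the coins of the closing. Then $W$ is fixed, and $\sigma_t=\Phi(\sigma_0)$ for a fixed function $\Phi$. For each state $\alpha$, consider a program which reads the opening string and simulates two copies of $\cA$ side by side, one coordinate at a time. The first copy performs the opening. The second starts at $\Phi(\alpha)$ and processes $\str{y(\Phi(\alpha))-X_0-W}$. The program stores two configurations, one entry of $X_0$ and a position in the closing coins, so its width is at most $2^{4S}$. The two copies end in $(\alpha,\gamma)$ exactly when $\sigma_0=\alpha$ and $\tau=\gamma$. Summing over $\alpha$, the use of $G(g_1)$ costs at most $2^{-9S}$.

Finally, with $g_1,g_2$ fixed, the closing is a read-once program in its coins, and using $G(g_3)$ costs at most $2^{-10S}$. Every run is therefore within $4\cdot2^{-6S}\le\lambda/2$ of the true run.
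\end{proof}

\paragraph{Collisions give almost periods.}
Fix a perturbed run, and imagine its middle phase continued for all $N$ blocks. For a state $\sigma$ that can occur at time $t$, let $\mu_{t,\sigma}$ be the law of $V_t$ given $\sigma_t=\sigma$. Write $\mu_{t,\sigma}+z$ for its translate by $z\in\Z^n$, and define
$$
\|z\|_{t,\sigma}=\Delta(\mu_{t,\sigma},\ \mu_{t,\sigma}+z).
$$
This function is symmetric and subadditive. Given $t$ and $\sigma_t=\sigma$, the closing for a final vector $y$ sees only $y-V_t$ and fresh coins. Thus, for $y,y'\in\Z^n$,
\begin{equation}\label{eq:closing}
\text{the conditional laws of $\tau$ for the final vectors $y$ and $y'$ are within distance }\|y-y'\|_{t,\sigma}.
\end{equation}

\begin{lemma}\label{lem:entropy}
There are nonnegative numbers $\psi_{t,\sigma}(X,\sigma')$, defined for every $X\in\Z^n$ and every state $\sigma'$ that can follow $\sigma$, such that
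$$
\|X-X'\|_{t,\sigma}\le\psi_{t,\sigma}(X,\sigma')+\psi_{t,\sigma}(X',\sigma')
\qquad\text{and}\qquad
\E\left[\psi_{t,\sigma_t}(X_{t+1},\sigma_{t+1})\right]\le\eta.
$$
The expectation is over the perturbed run and a uniform $t\in\{0,\ldots,N-1\}$.
\end{lemma}

\begin{proof}
Let $\psi_{t,\sigma}(X,\sigma')$ be the distance between $\mu_{t,\sigma}+X$ and the law of $V_{t+1}$ given $\sigma_t=\sigma$ and $\sigma_{t+1}=\sigma'$. The first assertion is the triangle inequality.

For fixed $t$, let $J_t$ be the mutual information between $X_{t+1}$ and $V_{t+1}$, conditioned on $(\sigma_t,\sigma_{t+1})$. Given $\sigma_t$, the vector $V_t$ is independent of $(X_{t+1},\sigma_{t+1})$. Therefore
$$
H(V_{t+1}\mid\sigma_{t+1})\ge H(V_{t+1}\mid\sigma_t,\sigma_{t+1})=J_t+H(V_{t+1}\mid\sigma_t,\sigma_{t+1},X_{t+1})=J_t+H(V_t\mid\sigma_t).
$$
We have $H(V_0\mid\sigma_0)\ge n\log R-S$ and $H(V_N)\le n\log M$. By \eqref{eq:ratio}, $\sum_{t<N}J_t\le S+2$. The same independence shows that $J_t$ is the expected Kullback--Leibler divergence between the two laws that define $\psi_{t,\sigma_t}(X_{t+1},\sigma_{t+1})$. The inequalities of Pinsker and Jensen now give $\E[\psi]\le\sqrt{(S+2)/N}$.
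\end{proof}

\paragraph{Finding collisions.}
Fix a state $\sigma$. For a seed $g$ and $u\in\{0,1\}^n$, take the block driven by $G(g)$, and flip the lowest bit of its $j$-th entry whenever $u_j=1$. Let $X(g,u)$ be the resulting vector, and let $F(g,u)$ be the state to which this block takes $\sigma$.

Let $I\subseteq[n]$, $j\notin I$ and $v\in\{0,1\}^n$. For each seed $g$ and state $\sigma'$, list the two sets
$$
\{u\in\{0,1\}^I:F(g,v\oplus u)=\sigma'\},\qquad\{u'\in\{0,1\}^I:F(g,v\oplus u'\oplus e_j)=\sigma'\}
$$
in lexicographic order, and match their elements in order until one list ends. Let $\cM(I,j,v)$ be the set of all triples $(g,u,u')$ with $u$ matched to $u'$. We say that $I$ \emph{spans} $j$ if there is a $v$ of Hamming weight at most $2S$ for which
\begin{equation}\label{eq:span}
|\cM(I,j,v)|\ge2^{\ell+|I|}/5.
\end{equation}
Start with $I=\emptyset$. As long as some $j\notin I$ is not spanned, add the least such $j$ to $I$. Let $I(\sigma)$ be the final set.

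\begin{claim}\label{claim:core}
$|I(\sigma)|<2S$.
\end{claim}

\begin{proof}
Suppose that the process adds $j_1,\ldots,j_{2S}$. Let $g$ be a uniform seed, let $b_1,\ldots,b_{2S}$ be independent uniform bits, and let $\sigma'=F(g,\sum_ib_ie_{j_i})$. Fix $i$ and condition on the values of $b_{i+1},\ldots,b_{2S}$. Put $I=\{j_1,\ldots,j_{i-1}\}$ and $v=\sum_{i'>i}b_{i'}e_{j_{i'}}$. The best guess for $b_i$ from $(g,\sigma')$ picks the longer of the two lists above. It errs with probability
$$
\frac{|\cM(I,j_i,v)|}{2^{\ell+|I|+1}}<\frac1{10},
$$
because $I$ does not span $j_i$. The binary entropy of $1/10$ is less than $1/2$, so Fano's inequality gives $H(b_i\mid g,\sigma',b_{i+1},\ldots,b_{2S})<1/2$. By the chain rule, $H(b_1,\ldots,b_{2S}\mid g,\sigma')<S$. But this entropy is at least $2S-H(\sigma')\ge S$, a contradiction.
\end{proof}

For $j\notin I(\sigma)$, let $v_j$ be the first vector which witnesses that $I(\sigma)$ spans $j$, and let $\cM_j=\cM(I(\sigma),j,v_j)$.

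\paragraph{The sketch.}
\textsc{Setup} samples $t,g_1,g_2,g_3$ and a uniform integer $\theta\in\{0,\ldots,2^{\ell+2S}-1\}$. It performs the opening and the middle of the seeded run to obtain $\sigma=\sigma_t$, and computes $I=I(\sigma)$. The key is $(t,g_1,g_2,g_3,\theta,\sigma,I)$.

The rows of $A$ are indexed by $I$, and all moduli equal $2D+1$. For $j\in I$, \textsc{Column} outputs $a_j=e_j$. For $j\notin I$, it finds the triple $(g,u,u')$ in position $\theta\bmod|\cM_j|$ of the lexicographic order on $\cM_j$. The two corresponding blocks differ by exactly one in coordinate $j$, differ by at most one in each coordinate of $I$, and agree elsewhere. So there is a unique $a_j\in\{-1,0,1\}^I$ with
\begin{equation}\label{eq:column}
X(g,v_j\oplus u'\oplus e_j)-X(g,v_j\oplus u)=\pm(e_j-a_j),
\end{equation}
and this is the output. Note that $A$ depends only on $\sigma$ and $\theta$.

Since $\|Ax\|_\infty\le D$, \textsc{Decode} recovers the integer vector $Ax\in\Z^I$ from its residues. It runs $\cA$ from the state $\sigma$ on $\str{Ax-V_t}$ with coins $G(g_3)$, and outputs the final state.

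The key has $O(\ell+S\log n)=O(S\Lambda)$ bits. Evaluating $F$ takes space $O(\ell)$, with sparse vectors stored by their supports. Testing membership in $\cM(I,j,v)$, counting its elements, finding an element in a given position and searching over $v$ take a constant number of nested loops over strings of $O(S\Lambda)$ bits. The greedy process only needs to remember its current set $I$. So the total space is $O(S\Lambda)$. The decoder recomputes each entry of $V_t$ from $g_1,g_2$ in time $N\cdot\poly(\ell)$, and its stream has length at most $nM+2SD\le T$.

\paragraph{Correctness.}
Fix $x$ with $\|x\|_1\le D$. If $x=0$ then $Ax=x$ and Lemma~\ref{lem:transfer} suffices, so assume $x\ne0$. Consider the following perturbed run. From a state $\sigma$, choose $j$ with probability $|x_j|/\|x\|_1$. If $j\in I(\sigma)$, flip nothing. Otherwise, choose $u\in\{0,1\}^{I(\sigma)}$ and $b\in\{0,1\}$ uniformly, and flip the lowest bits indicated by $v_j\oplus u\oplus be_j$.

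Fix $t$, $\sigma$ and $j\notin I=I(\sigma)$ with $x_j\ne0$. Write $\psi(g,u,b)$ for the value of $\psi_{t,\sigma}$ at the block and next state produced by $(g,u,b)$. The integer $\theta$ selects each triple of $\cM_j$ with probability at most $2/|\cM_j|$, and the two blocks of a triple lead to the same state. By \eqref{eq:column} and Lemma~\ref{lem:entropy},
$$
\E_\theta\|e_j-a_j\|_{t,\sigma}\le\frac{2}{|\cM_j|}\sum_{(g,u,u')\in\cM_j}\bigl(\psi(g,u,0)+\psi(g,u',1)\bigr)\le\frac{10}{2^{\ell+|I|}}\sum_{g,u,b}\psi(g,u,b)=20\,\E_{g,u,b}[\psi(g,u,b)].
$$
The second inequality uses \eqref{eq:span} and the fact that the triples form a matching. For $j\in I$ we have $e_j-a_j=0$. Since $x-Ax=\sum_jx_j(e_j-a_j)$, subadditivity and our choice of the law of $j$ give
$$
\E\,\|x-Ax\|_{t,\sigma_t}\le20\|x\|_1\cdot\E\left[\psi_{t,\sigma_t}(X_{t+1},\sigma_{t+1})\right]\le20D\eta.
$$

For fixed $\theta$, the map $\sigma\mapsto Ax$ is a target. By Lemma~\ref{lem:transfer}, the final state of the true run with target $x$ is within $\lambda$ of that of the perturbed run with target $x$. By \eqref{eq:closing}, changing the target to $Ax$ costs at most $20D\eta$ on average over $t$ and $\theta$. By Lemma~\ref{lem:transfer} again, passing to the seeded run with target $Ax$ costs at most $\lambda$. The final state of this last run is the output of \textsc{Decode}. \qed

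\section{Sketching with $O(S)$ bits}\label{sec:optimal}

We now compose $A$ with a homomorphism from $\Z^I$ to a group of order $2^{O(S)}$. Its kernel should contain no short vector that $\cA$ can detect. We cannot simply divide by the lattice generated by all undetectable vectors. A short vector in that lattice may be a sum of exponentially many generators, and their errors add up. Moreover, the matrix of the homomorphism has about $S^2$ bits, so it must be recomputed on demand.

\subsection{Finite quotients}

For $\cE\subseteq\Z^k$, let $m(\cE-\cE)$ be the set of sums of $m$ differences of elements of $\cE$.

\begin{lemma}\label{lem:quotient}
Let $U$ be a sufficiently large power of two, and let $k,c$ be integers with $k\le c$ and $\log U\le c\le U$. Put $B=U^{10}$ and $m=U^9$. Let $\cZ\subseteq\Z^k$ be a symmetric set which contains $m(\cE-\cE)$ for some $\cE\subseteq\{0,\ldots,B-1\}^k$ with $|\cE|\ge2^{-c}B^k$. Then there is a homomorphism $\varphi:\Z^k\to\prod_i\Z_{q_i}$ with $\prod_iq_i\le2^{O(c)}$ such that:
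\begin{enumerate}
\item[(i)] Every $x\in\ker\varphi$ with $\|x\|_\infty\le U$ is a sum of at most $U^{16}$ elements of $\cZ\cap[-U^{18},U^{18}]^k$.
\item[(ii)] The moduli and the matrix of $\varphi$ can be computed deterministically in space $O(c\log U)$, given only a membership oracle for $\cZ$.
\end{enumerate}
\end{lemma}

Let $s=\lceil10c/\log U\rceil$, so that $s\le U$ and $s\log U=O(c)$. Take Nisan's generator for width $2^{11c}$, and read its output, column by column, as a $k\times s$ matrix with entries in $\{0,\ldots,U^7-1\}$. We call the matrices so obtained \emph{succinct}. Their seeds have $O(c\log U)$ bits. The main step is the following claim.

\begin{claim}\label{claim:generators}
There are a succinct matrix $Y$ and an integer $1\le q\le U$ such that for every $j\in[k]$ there is an integer vector $c_j\in[-m,m]^s$ with $qe_j-Yc_j\in m(\cE-\cE)$.
\end{claim}

\begin{proof}
Let $\T=\mathbb R/\Z$. For a vector $\xi$ over $\T$, let $|\xi|$ be the largest distance of a coordinate from zero. Let $\mu$ be the uniform distribution on $\cE$. For $\xi\in\T^k$ put $\widehat\mu(\xi)=\sum_u\mu(u)\ee(\xi\cdot u)$ and
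$$
\rho(\xi)=\left(1-|\widehat\mu(\xi)|^2\right)^{1/2}=\left(\tfrac12\,\E_{u,u'\sim\mu}\,|1-\ee(\xi\cdot(u-u'))|^2\right)^{1/2}.
$$
The second expression shows that $\rho$ is subadditive. Let $\Gamma=\{\xi:\rho(\xi)\le1/2\}$.

\medskip\noindent\emph{Step 1: $\Gamma$ has a small net.}
Let $\zeta$ be uniform in $[-\frac1{4B},\frac1{4B}]^k$. For $u\in\cE$, the number $\kappa(u)=\E[\ee(\zeta\cdot u)]$ is real and at least $(2/\pi)^k\ge2^{-k}$. Let $f=\mu/\kappa$ on $\cE$, and $f=0$ elsewhere. Then $\widehat\mu(\xi)=\E[\widehat f(\xi+\zeta)]$. If points $\xi_1,\xi_2,\ldots$ are more than $\frac1{2B}$ apart, then the cubes of radius $\frac1{4B}$ around them are disjoint. By Cauchy--Schwarz and Parseval,
$$
\sum_i|\widehat\mu(\xi_i)|^2\le(2B)^k\int_{\T^k}|\widehat f|^2\le\frac{(2B)^k4^k}{|\cE|}\le2^{4c}.
$$
On $\Gamma$ we have $|\widehat\mu|^2\ge3/4$. Take a maximal such set of points in $\Gamma$, and round their coordinates to multiples of $1/B$. This gives a set $\mathcal N$ of at most $2^{4c+1}$ points, such that every point of $\Gamma$ is within $1/B$ of $\mathcal N$.

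\medskip\noindent\emph{Step 2: choosing $Y$.}
Call $\xi\in\mathcal N$ \emph{irregular} if $|h\xi|>U^{-6}$ for all $1\le h\le U$. Let $\xi$ be irregular, and let $y$ be uniform in $\{0,\ldots,U^7-1\}^k$. Summing a geometric series in one coordinate gives $|\E[\ee(h\xi\cdot y)]|\le\frac1{2U}$ for $0<|h|<U$. The Fej\'er kernel $\sum_{|h|<U}(1-|h|/U)\ee(h\theta)$ is nonnegative, and is at least $U/3$ when $|\theta|\le\frac1{2U}$. Its expectation at $\theta=\xi\cdot y$ is at most $2$. Hence
$$
\Pr\left[|\xi\cdot y|\le\tfrac1{2U}\right]\le6/U\le U^{-1/2}.
$$
For a uniform matrix $Y$, the event $|\xi Y|\le\frac1{2U}$ thus has probability at most $U^{-s/2}\le2^{-5c}$. This event is decided by a read-once program of width $2B\le2^{11c}$, which stores a sum modulo $B$ and a flag. So for a random succinct $Y$ its probability is at most $2^{-5c}+2^{-11c}$. By a union bound, there is a succinct $Y$ for which it fails for every irregular $\xi$. Fix this $Y$.

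Suppose that $\xi\in\Gamma$ and $|\xi Y|\le\frac1{4U}$. A nearest point $\xi'\in\mathcal N$ satisfies $|\xi'Y|\le\frac1{4U}+kU^7/B\le\frac1{2U}$, so it is not irregular. We conclude that
\begin{equation}\label{eq:torsion}
\text{if $\rho(\xi)\le\tfrac12$ and $|\xi Y|\le\tfrac1{4U}$, then $|\xi-\xi^*|\le2U^{-6}$ for some $\xi^*\in\T^k$ of order at most $U$.}
\end{equation}

\medskip\noindent\emph{Step 3: a common order.}
Let $\Gamma_0=\{\xi:\rho(\xi)\le U^{-2}/2,\ |\xi Y|\le U^{-3}/4\}$. Every sum of at most $U^2$ elements of $\Gamma_0$ satisfies the hypothesis of \eqref{eq:torsion}. Let $q$ be the least common multiple of the orders of the points $\xi^*$, for $\xi\in\Gamma_0$. We show that $q\le U$.

If not, pick such points one at a time, each increasing the least common multiple, until it first exceeds $U$. We pick at most $\log U+1\le U$ points, and the final value $q'$ lies in $(U,U^2]$. The group they generate has an element of order $q'$, and this element is a sum of at most $U^2$ of them, with repetitions. The corresponding sum of elements of $\Gamma_0$ is within $2U^{-4}$ of this element. By \eqref{eq:torsion}, it is also within $2U^{-6}$ of a point of order at most $U$. But distinct points of orders at most $U^2$ and $U$ are at least $U^{-3}$ apart, a contradiction.

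So $q\le U$, and $|q\xi|\le2U^{-5}$ for every $\xi\in\Gamma_0$.

\medskip\noindent\emph{Step 4: positivity.}
Let $\nu$ be the law of $\sum_{i=1}^m\bigl(u_i-u_i'+Y(b_i-b_i')\bigr)$, where $u_i,u_i'\in\cE$ and $b_i,b_i'\in\{0,1\}^s$ are uniform and independent. If $y_1,\ldots,y_s$ are the columns of $Y$, then
$$
\widehat\nu(\xi)=\Bigl(|\widehat\mu(\xi)|^2\prod_{i=1}^s\cos^2(\pi\,\xi\cdot y_i)\Bigr)^m\ge0.
$$
Outside $\Gamma_0$, this is at most $(1-U^{-6}/4)^m\le\exp(-U^3/4)$. Since $\widehat\nu\ge0$, the largest value of $\nu$ is $\nu(0)=\int\widehat\nu$. The support of $\nu$ has at most $U^{20k}$ points, so $\nu(0)\ge U^{-20U}$. On $\Gamma_0$ we have $\cos(2\pi q\xi_j)\ge1/2$. Therefore
$$
\nu(qe_j)=\int_{\T^k}\widehat\nu(\xi)\cos(2\pi q\xi_j)\,d\xi\ge\tfrac12U^{-20U}-\tfrac32\exp(-U^3/4)>0.
$$
Thus $qe_j$ lies in the support of $\nu$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:quotient}]
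Search for the first seed and the first $q\le U$ such that every $j$ has an integer vector $c_j\in[-m,m]^s$ with
$$
z_j:=qe_j-Yc_j\in\cZ.
$$
The search succeeds by Claim~\ref{claim:generators}. We store only the seed and $q$. We take $c_j$ to be the first valid vector, and find it again whenever it is needed. Note that $\|z_j\|_\infty\le U+sU^7m\le U^{18}$. Let $C$ be the $s\times k$ matrix with columns $c_j$. Put
$$
\cZ_0=\{z\in\cZ:\|z\|_\infty<B,\ Cz=0\},
$$
let $L\le\Z_q^k$ be the subgroup generated by $\cZ_0\bmod q$, and define
$$
\varphi(x)=\bigl(Cx\bmod U^{12},\ \ (x\bmod q)+L\bigr).
$$

The first component lies in a group of order $U^{12s}=2^{O(c)}$. For the second, $C$ takes at most $(2kmB+1)^s=2^{O(c)}$ values on $\cE$. So it is constant on some $\cE'\subseteq\cE$ of size at least $2^{-O(c)}B^k$. Then $\cE'-\cE'\subseteq\cZ_0$, and hence $\cE'\bmod q$ lies in one coset of $L$. Each residue class modulo $q$ contains at most $(2B/q)^k$ points of $\cE'$. It follows that $|L|\ge2^{-O(c)}q^k$, so $|\Z_q^k/L|\le2^{O(c)}$.

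To prove (i), let $\varphi(x)=0$ and $\|x\|_\infty\le U$. Since $\|Cx\|_\infty\le kmU<U^{12}$, we have $Cx=0$. The group $L$ is generated by at most $k\log q\le U^2$ elements of $\cZ_0$, and its exponent divides $q$. So $x=z+qw$, where $z$ is a sum of at most $U^3$ elements of $\cZ_0$ and $w\in\Z^k$. Then $Cw=0$ and $\|w\|_1\le U^{15}$, and
$$
qw=\sum_jw_jz_j+YCw=\sum_jw_jz_j.
$$
As $\cZ$ is symmetric, this writes $x$ as a sum of at most $U^3+U^{15}\le U^{16}$ elements of the required kind.

To prove (ii), it remains to write $\Z_q^k/L$ as a product of cyclic groups. Let
$$
K=\{a\in\Z_q^k:a\cdot z=0\text{ for all }z\in\cZ_0\}
$$
be the annihilator of $L$. Membership in $K$ is tested by enumerating $z$. Suppose that $K=\bigoplus_i\langle a_i\rangle$, where $a_i$ has order $q_i$. Then $x\mapsto(a_i\cdot x)_i$ has kernel $L$, its $i$-th coordinate lies in $(q/q_i)\Z_q\cong\Z_{q_i}$, and $\prod_iq_i=|\Z_q^k/L|$. So it suffices to enumerate such a basis.

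For a prime $p\mid q$ and $h\ge1$, let $K_{p,h}=\{p^{h-1}a:a\in K,\ p^ha=0\}$. These sets form a decreasing chain of subspaces of $(q/p)\Z_q^k\cong\F_p^k$. Select $v\in K_{p,h}$ if it is not in the span of $K_{p,h+1}$ and the lexicographically earlier elements of $K_{p,h}$. This is tested by enumerating the linear functionals on $\F_p^k$. For each selected $v$, output the first $a\in K$ with $p^{h-1}a=v$.

For each $p$, the selected vectors are linearly independent, so the cyclic groups generated by the outputs have a direct sum. The number of outputs of order $p^h$ is $\dim K_{p,h}-\dim K_{p,h+1}$, which is the number of factors $\Z_{p^h}$ in the primary decomposition of $K$. So the direct sum is all of $K$. Every computation above consists of a constant number of nested loops over strings of $O(c\log U)$ bits.
\end{proof}

\subsection{Proof of \Cref{thm:optimal}}

Let $U$ be the least power of two with $U\ge C_0nSD/\eps$, so that $T\ge U^{75}$. Use the sketch of \Cref{sec:ternary} with $B=U^{10}$ and $N=U^{61}$. Then $\eta\le U^{-30}$ and $\lambda\le U^{-75}$.

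Fix $t$ and a state $\sigma$ which occurs as $\sigma_t$ in the seeded run, and let $I=I(\sigma)$. Let $P$ be the set of $y\in\Z^I$ with $\|y\|_\infty\le U^{35}$. All these vectors satisfy $\|y\|_1\le T-2nM$. For $y\in P$, let $\pi_y$ be the law of $\tau$ in the seeded run with final vector $y$, conditioned on $\sigma_t=\sigma$. Define
$$
\cZ_{t,\sigma}=\left\{z\in\Z^I:\Delta(\pi_y,\pi_{y+z})\le U^{-18}\text{ whenever }y,y+z\in P\right\}.
$$
This set is symmetric. Membership in it can be decided exactly in space $O(S\Lambda)$, by enumerating $y$ and the final state and counting triples of seeds.

\begin{claim}\label{claim:dense}
With probability at least $1-3/U$ over $(t,\sigma)$ in the seeded run, $\cZ_{t,\sigma}$ satisfies the hypothesis of Lemma~\ref{lem:quotient} with $k=|I|$ and $c=2S$.
\end{claim}

\begin{proof}
Consider the perturbed run which, from each state $\sigma$, flips every bit of the entries in $I(\sigma)$ independently with probability $1/2$. Let $\|\cdot\|_{t,\sigma}$ and $\psi$ refer to this run, and let $\pi_y'$ be its analogue of $\pi_y$. If $\sigma$ cannot occur at time $t$ in this run, choose $\pi_y'$ arbitrarily.

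If two joint laws are within distance $\lambda$, then their conditional laws given the first variable are within $2\lambda$ on average. Apply this together with Lemma~\ref{lem:transfer} to the target which, for each $\sigma$, maximizes $\Delta(\pi_y,\pi'_y)$ over $y\in P$. We get $\E[\max_{y\in P}\Delta(\pi_y,\pi_y')]\le2\lambda$. Also, the laws of $(t,\sigma)$ in the two runs are within $\lambda$. By Markov's inequality and Lemma~\ref{lem:entropy}, with probability at least $1-2/U-\lambda$ the pair $(t,\sigma)$ can occur in both runs and satisfies
$$
\max_{y\in P}\Delta(\pi_y,\pi_y')\le2U\lambda,\qquad \E\left[\psi_{t,\sigma}(X_{t+1},\sigma_{t+1})\mid\sigma_t=\sigma\right]\le U\eta.
$$

Fix such a pair, and fix a seed $g$ for the next block under which the last expectation is still at most $U\eta$. Now $X_{t+1}$ is fixed outside $I$, is uniform in $\{0,\ldots,B-1\}^I$ on $I$, and determines $\sigma_{t+1}$. At least half of its $B^k$ values have $\psi\le2U\eta$. Among these, at least $2^{-S-1}B^k$ lead to the same next state. Let $\cE$ be the set of their restrictions to $I$. By Lemma~\ref{lem:entropy}, every $z\in m(\cE-\cE)$ has $\|z\|_{t,\sigma}\le4mU\eta$, where $m=U^9$. By \eqref{eq:closing}, whenever $y,y+z\in P$,
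$$
\Delta(\pi_y,\pi_{y+z})\le4mU\eta+4U\lambda\le U^{-18}.
$$
So $m(\cE-\cE)\subseteq\cZ_{t,\sigma}$.
\end{proof}

Let $\varphi$ be the homomorphism that Lemma~\ref{lem:quotient} computes from $\cZ_{t,\sigma}$. If its search fails, or if the group exceeds the size bound of the lemma, take $\varphi=0$. The new sketch has the same key as before, and maintains $\varphi(Ax)$. Its $j$-th column is $\varphi(a_j)$, and its size is $O(S)$. The decoder finds the first $y\in\{-D,\ldots,D\}^I$ with $\varphi(y)=\varphi(Ax)$, runs the decoder of \Cref{sec:ternary} on $y$, and applies the output routine of $\cA$. All of this takes space $O(S\Lambda)$.

Fix $x$ with $\|x\|_1\le D$. Condition on $\theta$ and on a pair $(t,\sigma)$ as in Claim~\ref{claim:dense}. This determines $Ax$ and $y$, and the states produced by the old and new decoders have laws $\pi_{Ax}$ and $\pi_y$. The vector $y-Ax$ lies in $\ker\varphi$, and $\|y-Ax\|_\infty\le2D\le U$. By Lemma~\ref{lem:quotient}(i), we can walk from $Ax$ to $y$ in at most $U^{16}$ steps from $\cZ_{t,\sigma}$, each of norm at most $U^{18}$. This walk stays inside $P$, so
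$$
\Delta(\pi_{Ax},\pi_y)\le U^{16}\cdot U^{-18}=U^{-2}.
$$
Together with \Cref{thm:simulation}, the error is at most $\delta+20D\eta+2\lambda+3/U+U^{-2}\le\delta+\eps$. \qed

\section{The time needed to find a sketch}\label{sec:lower}

The following bound applies to any compressing map, linear or not. It holds for integer updates and for updates modulo two.

\begin{theorem}\label{thm:lower}
For all $n$ and $S$ there is a family of deterministic streaming algorithms with $2^S$ states, each computing some function exactly on all streams, with the following property. Suppose that a randomized compiler makes at most $m$ oracle calls to the update routine, and outputs a map $\varphi$ on $\{0,1\}^n$ with at most $2^{n-3}$ values. Suppose also that for every algorithm in the family and every $x\in\{0,1\}^n$, the function value can be recovered from $\varphi(x)$ with probability at least $2/3$, by a decoder that knows the algorithm and the coins of the compiler. Then $m+1=\Omega(2^{S/2})$.
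\end{theorem}

\begin{proof}
A member of the family is given by a permutation $\beta$ of $\F_2^S$ and vectors $a_1,\ldots,a_n\in\F_2^S$. The initial state is $\beta(0)$, and an update to coordinate $j$ takes $\beta(u)$ to $\beta(u+a_j)$. The output is the state, so the function is $f(x)=\beta(\sum_jx_ja_j)$.

Choose a uniform member and run the compiler. Then choose $x\in\{0,1\}^n$ uniformly, and choose $x'$ uniformly subject to $\varphi(x')=\varphi(x)$. This needs no more oracle calls. On average, the most common value of $f$ occupies at least a $2/3$ fraction of the fiber of $x$. By convexity, $f(x)=f(x')$ with probability at least $4/9$. Also, $\Pr[x=x']\le1/8$. So with probability more than $1/4$ we find a nonzero $z=x\oplus x'$ with $\sum_jz_ja_j=0$.

On the other hand, the oracle can be simulated as in~\cite{S97}. Attach to every state seen so far a formal $\F_2$-linear form in the variables $a_1,\ldots,a_n$, and introduce a new variable whenever the compiler submits a state that it has not seen. Whenever a call produces a new form, answer with a uniform unused state. This simulation does not depend on the values of the variables. If we choose these values uniformly, then it can be coupled to agree with the true oracle unless two of the at most $2m+1$ distinct forms take the same value. Every nonzero form vanishes with probability $2^{-S}$. Hence $\bigl(\binom{2m+1}2+1\bigr)2^{-S}>1/4$.
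\end{proof}

\appendix
\section{Pseudorandom generators}\label{app:prg}

A \emph{read-once program} of width $2^w$ has $2^w$ states and reads its input bits once, from left to right. Its transition function is arbitrary and may depend on the position. We use Nisan's theorem in the following form.

\begin{theorem}[\cite{N92}]
For all integers $w$ and $L$ with $2\le L\le2^w$, there is a map $G:\{0,1\}^\ell\to\{0,1\}^L$ with $\ell=O(w\log L)$ such that the following holds. For every read-once program of width at most $2^w$, the law of its final state on a uniform input is within total variation distance $2^{-w}$ of the law of its final state on $G(g)$, for a uniform seed $g$. One algorithm, given $w,L,g$ and an index, computes the corresponding bit of $G(g)$ in space $O(\ell)$ and time $\poly(\ell)$.
\end{theorem}

Ignoring a suffix of the input, or flipping a fixed set of input bits, does not change the width of a program. So the same guarantee holds for prefixes of $G(g)$, and for $G(g)\oplus\omega$ with $\omega$ fixed.

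\end{document}
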